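\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Res}{\mathcal R}
\newcommand{\sP}{\#\mathsf P}
\newcommand{\PsP}{\mathsf P^{\#\mathsf P}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\NP}{\mathsf{NP}}

\begin{document}

\title{A Permanent-of-Gaussians Theorem for Arithmetic Circuits:\\ Mean-Square Hardness and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
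\maketitle

\begin{abstract}
We study the hardness of approximating the permanent of an $n\times n$ matrix $W$ of independent complex Gaussians. The Permanent-of-Gaussians Conjecture (Aaronson and Arkhipov '11), on which the hardness argument for approximate \emph{boson sampling} rests, asserts that this is $\sP$-hard at inverse polynomial error. The best known reductions require relative error $\exp(-n^{\delta})$.

We prove the mean-square form of the conjecture for every estimator that is a holomorphic function of the matrix, and in particular for all arithmetic circuits. The trivial estimate $0$ has mean-square error $n!$. We show that any holomorphic $f$ with mean-square error at most $(1-1/\poly(n))\,n!$ is $\sP$-hard to evaluate. Moreover, unless the polynomial hierarchy collapses, no efficiently computable holomorphic $f$ achieves even $(1-\exp(-n^{1/100}))\,n!$. The proof uses the symmetries of the permanent to turn an arbitrary error into weak local faults, and builds hard instances that tolerate such faults. We obtain analogous results for Gaussians with mean up to $n^{-1/2}$, for non-holomorphic polynomials of degree up to $n+n^{1/200}$, for $|\per(W)|^2$, and for multilinear estimators under any entry distribution. The conjecture for arbitrary Boolean algorithms remains open.
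\end{abstract}

\tableofcontents

\section{Introduction}

The permanent of an $n\times n$ matrix $X$ is the polynomial
\[
\per(X)=\sum_{\sigma\in S_n}\prod_i X_{i\sigma(i)}.
\]
Evaluating it is $\sP$-hard \cite{Valiant}, although it can be approximated efficiently when the entries are nonnegative \cite{JSV}. Much less is known about approximating it on typical inputs with mixed phases.

The most important such input is a matrix $W$ of i.i.d.\ standard complex Gaussians, for which $\E|\per(W)|^2=n!$. Aaronson and Arkhipov \cite{AA} showed that a classical algorithm for approximate boson sampling would collapse the polynomial hierarchy, given two conjectures about $\per(W)$. One of them, on anticoncentration, was recently proved by Koehler and Leung \cite{KL2}. The other is the \emph{Permanent-of-Gaussians Conjecture} (PGC). It states that $\PsP\subseteq\BPP^{\mathcal O}$ for every oracle $\mathcal O$ that estimates $\per(W)$ with inverse polynomial relative error and failure probability.

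\paragraph{Previous work.}
On the hardness side, Aaronson and Arkhipov adapted Lipton's interpolation argument \cite{Lipton} to show that computing $\per(W)$ almost exactly is hard on average. The tolerated error was improved by Bouland, Fefferman, Landau and Liu \cite{BFLL}. The strongest result is due to Bouland, Datta, Fefferman and Hern\'andez \cite{BDFH}: for every $\delta>0$, estimating $|\per(W)|^2$ to within $n!\exp(-O(n^\delta))$ is $\sP$-hard under $\BPP^{\NP}$ reductions.

On the algorithmic side, the permanent can be approximated when the entries have a small nonzero mean. Following Eldar and Mehraban \cite{EM} and Ji, Jin and Lu \cite{JJL}, Koehler and Leung \cite{KL1} gave a polynomial time algorithm for mean $n^{-1/3+\beta}$, for any $\beta>0$. They also showed that the zeros of $\per(zJ+W)$, where $J$ is the all-ones matrix, obstruct their Taylor expansion at mean of order $n^{-1/2}$. This is the starting point of the present work. Their obstruction concerns one particular expansion, and we ask whether \emph{any} efficiently computable analytic expression can approximate the permanent at mean $n^{-1/2}$ or at mean zero.

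\paragraph{Our results.}
A \emph{holomorphic estimator} is a family $f=(f_{n,\omega})$ of entire functions on $\C^{n\times n}$, where the seed $\omega$ consists of at most $\poly(n)$ uniformly random bits. An oracle for $f$ takes $\omega$, a matrix $X$ with entries in $\mathbb Q[i]$ and a number $b$ in unary, and returns $f_{n,\omega}(X)$ to within $2^{-b}$. Every deterministic or randomized arithmetic circuit defines such an estimator. Examples include Gurvits's estimator \cite{Gurvits}, truncated expansions in subpermanents, and linear combinations of determinants.

Our main result is that a holomorphic estimator that does noticeably better than outputting $0$ is as hard as the exact permanent.

\begin{thm}[Short version of Theorem~\ref{thm:main}]\label{thm:short}
Let $f$ be a holomorphic estimator such that, for all large $n$,
\begin{equation}\label{eq:adv}
\E\,\bigl|f_{n,\omega}(W)-\per(W)\bigr|^2\le(1-\eta_n)\,n!.
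\end{equation}
\begin{enumerate}
\item[(i)] If $\eta_n\ge 1/\poly(n)$, then $\PsP\subseteq\BPP^{f}$.
\item[(ii)] If $\eta_n\ge\exp(-n^{1/100})$, then $\PsP\subseteq\BPP^{\NP^{f}}$.
\end{enumerate}
\end{thm}

For this class of algorithms, the theorem raises the tolerated relative error from $\exp(-n^\delta)$, past the inverse polynomial error in the PGC, to $1-\exp(-n^{\Omega(1)})$. Some lower bound on $\eta_n$ is needed, since a suitable multiple of the product of the row sums achieves $\eta_n=n!/n^n\ge e^{-n}$.

The theorem can also be read without probability: every polynomial whose coefficient vector has inverse polynomial correlation with that of the permanent, in the Bombieri inner product, is $\sP$-hard. For instance, $\sum_\sigma w(\sigma)\prod_iX_{i\sigma(i)}$ is $\sP$-hard for \emph{every} choice of weights $w(\sigma)\in[1,2]$. So is the sum of any set containing one percent of the monomials of the permanent.

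We also prove hardness for Gaussian matrices with mean at most $n^{-1/2}$, the scale of the obstruction in \cite{KL1}. Further results cover real Gaussians, non-holomorphic polynomials of degree slightly above $n$, the boson sampling probabilities $|\per(W)|^2$, and general entry distributions.

\paragraph{What is not proved.}
We do not prove the PGC in full, and we obtain no lower bound for general classical samplers. There are two restrictions. First, our reduction evaluates $f$ at atypical matrices, where an arbitrary oracle could return anything; holomorphy is what ties these values to the typical ones. The result of \cite{BDFH} has no such restriction, so neither theorem contains the other. Second, we measure error in mean square. A high-probability guarantee suffices if the output has second moment at most $\poly(n)\,n!$ and the failure probability is a small enough inverse polynomial (Corollary~\ref{cor:gpe}). Heavy-tailed estimators, such as the exponential of a truncated Taylor series, are not covered.

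\subsection{Further related work}
Placing a small hard matrix in direct sum with a large all-ones block, and extracting a coefficient, are ideas from \cite{BDFH}. There the all-ones block magnifies the permanent. Here it also averages the error.

Fujii \cite{Fujii} used error detection to show that the hardness of quantum circuits survives local stochastic noise; see also \cite{BFLL}. Expansions over sets of faults are standard in quantum fault tolerance \cite{AGP}. In those works locality of the noise is an assumption, whereas we must derive it. Our encoding is based on computing with secret shares \cite{BGW} and is in the spirit of private circuits \cite{ISW}. The gadgets that convert it into a permanent follow Valiant's method \cite{Valiant}.

Kalai and Kindler \cite{KK} studied mean-square approximation of $|\per(W)|^2$ by polynomials of low degree. Hardness of the permanent has also been used against specific kinds of approximation, namely short sums of coherent states \cite{CC} and, at exponentially small error, short sums of stabilizer states \cite{MT}.

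\section{Overview}\label{sec:overview}

\subsection{Fock space perspective}
Write an entire function as $f(X)=\sum_\alpha f_\alpha X^\alpha$, where $\alpha$ ranges over $n\times n$ matrices of nonnegative integers, and let $\alpha!=\prod_{ij}\alpha_{ij}!$. Monomials are orthogonal under the complex Gaussian measure, so
\[
\langle f,h\rangle:=\E\, f(W)\overline{h(W)}=\sum_\alpha f_\alpha\overline{h_\alpha}\,\alpha!.
\]
We write $\|f\|$ for the corresponding norm, and use the same notation for other sets of variables. Thus $\|\per\|^2=n!$. By Cauchy--Schwarz,
\begin{equation}\label{eq:pointwise}
|f(X)|\le\|f\|\exp(\|X\|_F^2/2).
\end{equation}
So a bound on the average error gives some control at every point, although this bound is far too weak to use directly.

We view $\alpha$ as a bipartite multigraph on the rows and columns. The permanent is the sum over perfect matchings. The error $f-\per$ may reweight the matchings, and may also contain graphs with isolated vertices, vertices of high degree and multiple edges.

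\subsection{Previous approaches}
The reductions of \cite{AA,BFLL,BDFH} restrict the oracle to a line through a Gaussian matrix and recover a univariate polynomial from its values on a short interval. For a hard instance of size $m$ the polynomial has degree at least $m$, and the error grows by a factor exponential in $m$. Taking $m$ to be a small power of $n$ leads to the tolerance $\exp(-n^\delta)$. Knowing that the oracle is a polynomial does not by itself remove this loss, because the worst errors for extrapolation are polynomials.

\subsection{New approach}

\paragraph{From arbitrary errors to local faults.}
We permute the rows and columns at random and multiply them by random phases. This changes the permanent only by a known phase. We then evaluate the estimator at $B\oplus J$, where $B$ is an $m\times m$ hard instance and $m\ll n$.

To see why this helps, suppose that $f$ only reweights each permutation $\sigma$ by $w(\sigma)$. The value at $B\oplus J$ then depends only on the conditional mean of $w$ given $m$ of the $n$ edges of $\sigma$. A component of $w$ that involves $j$ rows survives only if all of them are among the $m$ chosen rows, which has probability about $(m/n)^j$. Monomials that are not matchings are damped for a different reason: at $J$, the regular degree sequence carries more weight than any other.

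Section~\ref{sec:faults} makes this precise for an arbitrary $f$. The result of the evaluation is a sum of terms
\[
(\text{coefficient})\times(\text{monomial of degree $j$ in }B)\times(\text{permanent of $B$ with $j$ rows and columns deleted}),
\]
whose coefficients have root mean square at most $(\poly(m)/n^{1/4})^j\,\|f\|/\sqrt{n!}$. We regard such a term as $j$ faults in the instance $B$.

\paragraph{Fault-tolerant instances.}
Even one fault is usually fatal. The permanent of a hard instance involves exponential cancellation, and deleting a single row and column can destroy it. We need instances whose minors inherit the cancellation. Write $B^{(a,b)}$ for $B$ with the rows in $a$ and the columns in $b$ deleted.

\begin{defn}\label{def:cond}
Let $\Lambda\ge1$. A real square matrix $B$ is \emph{$\Lambda$-conditioned} if its entries have modulus at most $\Lambda$, $\per(B)\ne0$, and
\[
|\per(B^{(a,b)})|\le\Lambda^{j}\,|\per(B)|\qquad\text{whenever }|a|=|b|=j.
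\]
The empty matrix has permanent $1$.
\end{defn}

For such $B$ the fault expansion is dominated by a geometric series, so $f$ yields an estimate of $\per(B)$ with controlled \emph{relative} variance. Section~\ref{sec:instances} shows that finding the sign of the permanent is $\sP$-hard for $\Lambda$-conditioned matrices, with $\Lambda$ an absolute constant. The idea is to secret-share the summation variables of an exponential sum. A few faults then carry no information about the variables, so they cannot disturb the cancellation.

\subsection{Organization}
Section~\ref{sec:prelim} collects standard tools. Sections~\ref{sec:faults} and~\ref{sec:instances} carry out the two steps above and are independent of each other. Section~\ref{sec:hardness} combines them to prove the main theorem. Section~\ref{sec:univ} treats other estimators and entry distributions.

\section{Preliminaries}\label{sec:prelim}
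We write $(n)_k=n(n-1)\cdots(n-k+1)$. Edges of multigraphs are counted with multiplicity.

\subsection{Counting complexity}
Call $P\in\F_2[x_1,\dots,x_\ell]$ \emph{cubic} if it has degree at most three and no constant term. Set
\[
z(P):=\E_{x\in\F_2^\ell}(-1)^{P(x)}.
\]
If $z(P)\ne0$, then $|z(P)|\ge2^{-\ell}$. The next lemma is standard; compare \cite{EK,AA}.

\begin{lem}\label{lem:cubic}
Given a cubic $P$ with $z(P)\ne0$, it is $\sP$-hard under Turing reductions to find the sign of $z(P)$. The same holds for approximating $|z(P)|$ within a factor $1.01$.
\end{lem}
\begin{proof}
Let $N$ be the value of a $\sP$ function. For any integer $a$ we can build a NAND circuit $C$ with $\sum_x(-1)^{C(x)}=4(N-a)+2\neq0$, by the closure properties of gap functions \cite{FFK}. Introduce variables $w_g,y_g$ for each gate $g$, and let
\[
P=w_{\mathrm{out}}+\sum_g y_g\,(w_g+1+w_{g'}w_{g''}),
\]
where $w_{g'},w_{g''}$ are the variables feeding $g$. Averaging over $y$ forces every gate to be correct. Hence $z(P)$ is a known positive multiple of $N-a+\frac12$, and its sign determines $N$ by binary search.

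For the second claim, start from $a=0$ and maintain $a\le N$. Let $e$ be the estimate of $N-a+\frac12$. If $e<1$, then $N=a$. Otherwise add $\lceil e/3\rceil$ to $a$; this number lies between $(N-a)/4$ and $N-a$.
\end{proof}

We also use Stockmeyer's theorem \cite{Stockmeyer}: if $h:\{0,1\}^t\to\mathbb Z_{\ge0}$ is computable in polynomial time with an oracle $\mathcal O$, then $\sum_xh(x)$ can be approximated within a factor $2$ in randomized polynomial time with an $\NP^{\mathcal O}$ oracle.

\subsection{Configuration model}
Let $r,c\in\mathbb Z_{\ge0}^n$ both have sum $n$. Give row $i$ exactly $r_i$ half-edges and column $i$ exactly $c_i$ half-edges, and match the two sides uniformly at random. The resulting multigraph has law
\[
\nu(\alpha)=\frac{r!\,c!}{n!\,\alpha!}
\]
on the multigraphs with degrees $(r,c)$, where $r!=\prod_ir_i!$.

Let $H$ be a multigraph on a subset of the vertices. We say that $\alpha$ \emph{contains} $H$ if $H$ is a union of connected components of $\alpha$. If $H$ has $e$ edges and each of its vertices has the prescribed degree, then counting matchings of half-edges gives
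\begin{equation}\label{eq:config}
\nu(\alpha\text{ contains }H)=\frac{\theta(H)}{(n)_e},\qquad
\theta(H):=\frac{\prod_{v}\deg_H(v)!}{\prod_{ij}H_{ij}!}.
\end{equation}
Adding a disjoint single edge to $H$ does not change $\theta(H)$.

\subsection{Combinatorial identities}
Since $1/(N-1)_q-1/(N)_q=q/(N)_{q+1}$, induction on $k$ gives
\begin{equation}\label{eq:diff}
\sum_{i=0}^k(-1)^{k-i}\binom ki\frac1{(N-i)_q}=\frac{q(q+1)\cdots(q+k-1)}{(N)_{q+k}}\qquad(N\ge q+k).
\end{equation}
We need two facts about Reed--Muller codes.

\begin{lem}\label{lem:rm}
Let $T=\F_2^{3d+1}\setminus\{0\}$.
\begin{enumerate}
\item[(a)] If $p:\F_2^{3d+1}\to\F_2$ has degree at most $3d$, then $p(0)=\sum_{t\in T}p(t)$.
\item[(b)] If $T_0\subseteq T$ and $|T_0|<2^d$, then some $q$ of degree at most $d$ has $q(0)=1$ and vanishes on $T_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Every monomial of degree at most $3d$ omits a variable, so it sums to zero over the whole space. This proves (a). A fixed $t\ne0$ lies in the common kernel of $d$ random linear forms with probability $2^{-d}$. So some such kernel avoids $T_0$, and its indicator proves (b).
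\end{proof}

\section{Fault expansion of an arbitrary estimator}\label{sec:faults}

\paragraph{Setup.}
Let $f$ be entire on $\C^{n\times n}$ with $\|f\|<\infty$. Let $g=(u,v,\pi,\tau)$ consist of independent uniform $(n+1)$st roots of unity $u_1,\dots,u_n,v_1,\dots,v_n$ and independent uniform permutations $\pi,\tau\in S_n$. Define
\[
(gX)_{\pi(i)\tau(j)}:=u_{\pi(i)}v_{\tau(j)}X_{ij},\qquad
f^g(X):=\frac{f(gX)}{\prod_iu_iv_i}.
\]
For an $m\times m$ matrix $B$, define
\[
\Res f(B):=\frac1{(n-m)!}\,[s^mt^{n-m}]\,f(sB\oplus tJ_{n-m}),
\]
where the brackets denote a Taylor coefficient. Then $\per^g=\per$ and $\Res\per(B)=\per(B)$. Only the homogeneous part of $f$ of degree $n$ contributes to $\Res f^g$. Discarding the other parts preserves $\langle f,\per\rangle$ and does not increase $\|f\|$, so in this section we assume that $f$ is homogeneous of degree $n$.

\paragraph{First moment.}
Averaging over $u,v$ removes every monomial that is not a perfect matching. Averaging over $\pi,\tau$ replaces the remaining coefficients by their mean. Therefore
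\begin{equation}\label{eq:mean}
\E_g f^g=\frac{\langle f,\per\rangle}{n!}\,\per.
\end{equation}

\subsection{Exact formulas}
A \emph{pattern of size $j$} is a triple $\varphi=(a,b,\beta)$, where $a$ is a set of $j$ rows, $b$ is a set of $j$ columns, and $\beta$ is a multigraph with $j$ edges between $a$ and $b$. It may have isolated vertices. Let $I(\varphi)$ be the set of its \emph{isolated edges}, that is, its components with exactly one edge. For $S\subseteq I(\varphi)$, let $\varphi-S$ be the pattern obtained by deleting these edges and their endpoints. Define
\[
A_f(\varphi):=\frac1{(n-j)!}\sum_{\alpha\text{ contains }\varphi}f_\alpha,\qquad
\gamma_f(\varphi):=\sum_{S\subseteq I(\varphi)}(-1)^{|S|}A_f(\varphi-S).
\]
For the permanent, $\gamma(\varnothing)=1$ and all other $\gamma(\varphi)$ vanish.

\begin{lem}[Fault expansion]\label{lem:expansion}
For every $m\times m$ matrix $B$,
\[
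\Res f(B)=\sum_{\varphi=(a,b,\beta):\ a,b\subseteq[m]}\gamma_f(\varphi)\,B^\beta\per(B^{(a,b)}).
\]
\end{lem}
\begin{proof}
By definition, $\Res f(B)=\sum_{\varphi'}A_f(\varphi')B^{\beta'}$, where the sum is over patterns $\varphi'=([m],[m],\beta')$. M\"obius inversion gives $A_f(\varphi')=\sum_{S\subseteq I(\varphi')}\gamma_f(\varphi'-S)$. Choosing $(\varphi',S)$ is the same as choosing a pattern $\varphi=\varphi'-S$ together with a perfect matching $S$ of the remaining rows and columns. The sum over $S$ is $\per(B^{(a,b)})$.
\end{proof}

\subsection{Averaged second-moment estimate}

\begin{prop}[Faults are weak]\label{prop:weak}
We have $\E_g|\gamma_{f^g}(\varnothing)|^2\le\|f\|^2/n!$. For every pattern $\varphi$ of size $1\le j\le n/4$,
\[
\E_g|\gamma_{f^g}(\varphi)|^2\le\left(\frac{1152\,j^7}{\sqrt n}\right)^{j}\frac{\|f\|^2}{n!}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1: fixing the degrees.}
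Split $f$ according to the degrees $(r,c)$ of its monomials. The pieces are orthogonal in Fock space, and in $f^g$ they are multiplied by distinct characters of $(u,v)$. Both sides of each inequality are therefore additive over the pieces, and we may assume that $f$ has a single degree sequence $(r,c)$.

Let $\Delta$ be the number of vertices of degree zero. Since the degrees have mean one, $\Delta=\sum_v(\deg(v)-1)_+$. As $t!\ge2^{t-1}$, it follows that
\begin{equation}\label{eq:damp}
r!\,c!\ge2^{\Delta}.
\end{equation}
Call a vertex \emph{irregular} if its degree is not one. There are at most $2\Delta$ irregular vertices.

Put $w(\alpha):=f_\alpha\,\alpha!/\sqrt{r!\,c!}$. Under the configuration law $\nu$,
\[
\E_\nu|w|^2=\frac{\|f\|^2}{n!},\qquad
A_f(\varphi)=\frac{(n)_j}{\sqrt{r!\,c!}}\;\E_\nu\bigl[w\,\mathbf 1\{\alpha\text{ contains }\varphi\}\bigr].
\]
The claim for the empty pattern follows from Cauchy--Schwarz.

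\medskip\noindent
\textbf{Step 2: reduction to a Gram matrix.}
A \emph{placement} $x$ of $\varphi=(a,b,\beta)$ is a pair of injections $a\to[n]$ and $b\to[n]$. The random variable $|\gamma_{f^g}(\varphi)|$ has the same law as $|\gamma_f(x\varphi)|$ for a uniform placement $x$. Moreover $\gamma_f(x\varphi)=\E_\nu[w\psi_x]/\sqrt{r!\,c!}$, where
\[
\psi_x(\alpha):=\sum_{S\subseteq I(\varphi)}(-1)^{|S|}\,(n)_{j-|S|}\,\mathbf 1\{\alpha\text{ contains }x(\varphi-S)\}.
\]
Let $G(x,y):=\E_\nu[\psi_x\psi_y]$. The largest eigenvalue of $G$ is at most its largest absolute row sum. With \eqref{eq:damp}, this gives
\begin{equation}\label{eq:schur}
\E_x|\gamma_f(x\varphi)|^2\le2^{-\Delta}\,\frac{\|f\|^2}{n!}\,\max_x\E_y|G(x,y)|.
\end{equation}

\medskip\noindent
\textbf{Step 3: cancellation in one entry.}
Fix $x$ and $y$. Let $U$ be the set of vertices of $\varphi$ that $y$ sends either to an irregular vertex or into the image of $x$. Call an isolated edge of $\varphi$ \emph{free} if neither endpoint is in $U$. Let $k$ be the number of free edges. Let $h$ be the total number of edges in the components of $\varphi$ that lie entirely in $U$. We claim that
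\begin{equation}\label{eq:entry}
|G(x,y)|\le(32j^5)^j\,n^{h-k}.
\end{equation}

Expand both factors of $\psi_x\psi_y$. Fix the subpattern $\varphi_1$ used for $x$, and the part $\varphi_2$ of the subpattern used for $y$ that remains after removing free edges. There are at most $4^j$ choices. Let $j_1,j_2$ be the sizes of $\varphi_1,\varphi_2$. It remains to sum over the sets of free edges added to $\varphi_2$.

All these terms vanish unless some $\alpha$ with degrees $(r,c)$ contains both $x\varphi_1$ and $y\varphi_2$. In that case, any two components of these graphs are equal or vertex-disjoint. Say their union $H$ has $j_2+q$ edges. A shared component comes from a component of $\varphi$ lying in $U$, so
\[
j_1-h\le q\le j.
\]
Also $\theta(H)\le(j!)^4\le j^{4j}$. The free edges are placed on vertices of degree one outside $H$. By \eqref{eq:config}, the probability that $\alpha$ contains $H$ and $i$ given free edges is $\theta(H)/(n)_{j_2+q+i}$. So, up to sign, the sum over free edges is
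\[
\theta(H)\,(n)_{j_1}\sum_{i=0}^k(-1)^{k-i}\binom ki\frac{(n)_{j_2+i}}{(n)_{j_2+q+i}}
=\theta(H)\,(n)_{j_1}\,\frac{q(q+1)\cdots(q+k-1)}{(n-j_2)_{q+k}},
\]
where we used \eqref{eq:diff} with $N=n-j_2$. Since $j_2+k+q\le2j\le n/2$, this is at most
\[
j^{4j}\,n^{j_1}\,(2j)^k\,(2/n)^{q+k}\le(8j^5)^j\,n^{h-k}.
\]
This proves \eqref{eq:entry}.

\medskip\noindent
\textbf{Step 4: counting powers of $n$.}
We claim that if $G(x,y)\ne0$, then
\begin{equation}\label{eq:power}
|U|-h+k\ge j/2.
\end{equation}
Let $C$ range over the components of $\varphi$ that have an edge, and say $C$ has $e_C$ edges and $v_C$ vertices. Since $\varphi$ has $j$ edges and $2j$ vertices, it has exactly $\sum_C(2e_C-v_C)$ isolated vertices. Unless $y$ sends all of them to vertices of degree zero, $\psi_y$ vanishes. So they all lie in $U$, and
\[
|U|-h+k=\sum_C\Bigl(2e_C-v_C+|U\cap C|-e_C\mathbf 1\{C\subseteq U\}+\mathbf 1\{C\text{ is free}\}\Bigr).
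\]
If $C\subseteq U$, the summand is $e_C$. If $C\not\subseteq U$ and $e_C=1$, it is $1$. If $C\not\subseteq U$ and $e_C\ge2$, it is at least $2e_C-v_C\ge e_C-1\ge e_C/2$. Summing over $C$ gives \eqref{eq:power}.

\medskip\noindent
\textbf{Step 5: conclusion.}
For fixed $x$, a uniform $y$ puts a given set $U_0$ inside $U$ with probability at most $(2(j+2\Delta)/n)^{|U_0|}$. Summing over the subsets $U_0$ of the $2j$ vertices gives
\[
\E_y\,n^{|U|}\le(1+2j+4\Delta)^{2j}\le(3j+4\Delta)^{2j}.
\]
Since $(3+4s)2^{-s/2}\le6$ for $s\ge0$, we have $2^{-\Delta}(3j+4\Delta)^{2j}\le(6j)^{2j}$. Combining this with \eqref{eq:schur}, \eqref{eq:entry} and \eqref{eq:power},
\[
\E_x|\gamma_f(x\varphi)|^2\le\frac{\|f\|^2}{n!}\,(32j^5)^j\,n^{-j/2}\,(6j)^{2j},
\]
which is the stated bound.
\end{proof}

\subsection{Relative variance on well-conditioned matrices}

\begin{thm}\label{thm:transfer}
Let $B$ be a $\Lambda$-conditioned $m\times m$ matrix, with $m\ge(68\Lambda^2)^2$, and let $n\ge m^{32}$. Then every entire $f$ on $\C^{n\times n}$ with $\|f\|<\infty$ satisfies
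\[
\E_g\,\Res f^g(B)=\frac{\langle f,\per\rangle}{n!}\,\per(B),\qquad
\E_g|\Res f^g(B)|^2\le4\,\frac{\|f\|^2}{n!}\,|\per(B)|^2.
\]
\end{thm}
\begin{proof}
The first identity follows from \eqref{eq:mean}. For the second, note that there are at most $m^{4j}$ patterns of size $j$ in $[m]\times[m]$, and each satisfies $|B^\beta\per(B^{(a,b)})|\le\Lambda^{2j}|\per(B)|$. By Lemma~\ref{lem:expansion}, Proposition~\ref{prop:weak} and Minkowski's inequality,
\[
\bigl(\E_g|\Res f^g(B)|^2\bigr)^{1/2}\le\frac{\|f\|}{\sqrt{n!}}\,|\per(B)|\sum_{j=0}^m\left(\frac{34\,\Lambda^2m^{15/2}}{n^{1/4}}\right)^j.
\]
The ratio of the geometric series is at most $34\Lambda^2/\sqrt m\le1/2$.
\end{proof}

\section{Well-conditioned hard instances}\label{sec:instances}

\begin{thm}\label{thm:instances}
There is an absolute constant $\Lambda$ with the following property. Given a cubic $P$ with $z(P)\neq0$, one can compute in polynomial time a positive integer $\kappa$ and a $\Lambda$-conditioned matrix $B$, with entries in $\frac12\mathbb Z$, such that $\per(B)=\kappa\,z(P)$.
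\end{thm}

\paragraph{Setup.}
A \emph{network} is a finite graph without loops whose edges, called \emph{wires}, carry bits. Each node $v$ has degree between one and three, and has a function $F_v$ from the values of its wires to $\{0,1,-1\}$. The partition function is $Z:=\sum_\sigma\prod_vF_v(\sigma)$, where $\sigma$ ranges over assignments to the wires. For a set $D$ of \emph{damaged} nodes and an assignment $y$ to the wires meeting $D$, let
\[
Z(D,y):=\sum_{\sigma\text{ extends }y}\ \prod_{v\notin D}F_v(\sigma).
\]
We first build a network that tolerates damage, and then express it as a permanent.

\subsection{Secret-shared exponential sums}

\begin{lem}\label{lem:network}
Given a cubic $P$ in $\ell$ variables with $z(P)\ne0$, one can compute in polynomial time a network and a positive integer $\kappa$ such that $Z=\kappa\,z(P)$ and
\[
|Z(D,y)|\le2^{|D|}\,|Z|\qquad\text{for all }D,y.
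\]
\end{lem}

\begin{proof}
\textbf{Step 1: construction.}
Let $d$ be the least integer with $2^d>\ell$. Call the elements of $T=\F_2^{3d+1}\setminus\{0\}$ \emph{sites}; there are at most $16\ell^3$ of them. Let $\mathcal C\subseteq\F_2^T$ consist of the restrictions of polynomials of degree at most $d$. By Lemma~\ref{lem:rm}(a), a codeword determines the value of its polynomial at $0$, and every $p=(p_1,\dots,p_\ell)\in\mathcal C^\ell$ satisfies
\begin{equation}\label{eq:transversal}
P(p(0))=\sum_{t\in T}P(p(t)).
\end{equation}

We use three types of nodes. A \emph{copy node} is the indicator that its wires are equal. A \emph{parity node} is the indicator that they sum to zero. A \emph{sign node} is $-1$ raised to their product. Every node belongs to a site, and some nodes also belong to one of $\ell+1$ \emph{rounds}.
\begin{itemize}
\item For each $i\in[\ell]$ and site $t$, there is a copy node $M_{i,t}$ at $t$.
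\item For each monomial of $P$ and site $t$, there is a sign node at $t$. It is wired to the nodes $M_{i,t}$ of the variables in that monomial.
\item For each $i$, $t$ and round $\rho$, there is a copy node $M_{i,t,\rho}$ at $t$ in round $\rho$. It is wired to $M_{i,t}$.
\item For each $i$, round $\rho$ and vector $h$ in a fixed basis of $\mathcal C^\perp$, there is a \emph{test}. It consists of one parity node at every site, all in round $\rho$, with a wire between every two of them. If $h(t)=1$, the parity node at $t$ is also wired to $M_{i,t,\rho}$.
\end{itemize}
Finally, replace each copy or parity node of degree above three by a path of degree-three nodes of the same type, site and round. The path imposes the original constraint, and its internal wires are linear functions of the external ones.

\medskip\noindent
\textbf{Step 2: the undamaged network.}
Let $V$ be the $\F_2$-vector space of assignments that satisfy all copy and parity nodes. Set $\kappa:=|V|$, which is computable by Gaussian elimination. Summing the constraints of a test shows that the word $(p_i(t))_{t\in T}$ carried by the nodes $M_{i,t,\rho}$ is orthogonal to $h$. So the nodes of any single round force $p_i\in\mathcal C$ for all $i$.

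Conversely, every $p\in\mathcal C^\ell$ extends to an element of $V$. In each test the number of sites with $h(t)p_i(t)=1$ is even. Pair these sites up, and set to $1$ exactly those wires between parity nodes that join a pair. This extension has the following property:
\begin{equation}\label{eq:quiet}
\text{if }p(t)=0\text{, then every wire meeting a node at site $t$ carries }0.
\end{equation}
By \eqref{eq:transversal}, the weight of an element of $V$ is $(-1)^{P(p(0))}$. The map $V\to\F_2^\ell$ given by $p(0)$ is linear and onto. Hence $Z=\kappa\,z(P)$.

\medskip\noindent
\textbf{Step 3: large damage.}
Let $V_{D,y}$ be the set of assignments that extend $y$ and satisfy the copy and parity nodes outside $D$. The difference of two such assignments vanishes on all wires meeting $D$. It therefore satisfies the constraints in $D$ as well, and lies in $V$. So
\[
|Z(D,y)|\le|V_{D,y}|\le\kappa\le2^\ell|Z|.
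\]
This proves the lemma when $|D|\ge\ell$.

\medskip\noindent
\textbf{Step 4: small damage.}
Suppose $|D|\le\ell$. Let $T_0$ be the set of sites of the nodes in $D$, and choose a round with no node in $D$. For $\sigma\in V_{D,y}$, the copy nodes of this round carry some $p\in\mathcal C^\ell$. At every site $t\notin T_0$ the sign nodes receive $p(t)$. By \eqref{eq:transversal}, the weight of $\sigma$ is
\[
(-1)^{P(p(0))}\,\varepsilon(\sigma),
\]
where $\varepsilon(\sigma)$ is the product of $\prod_{t\in T_0}(-1)^{P(p(t))}$ and the undamaged sign nodes at $T_0$. Thus $\varepsilon(\sigma)=\pm1$ depends only on wires that meet nodes at sites in $T_0$.

Take $q$ from Lemma~\ref{lem:rm}(b). For each $i\in[\ell]$, let $\sigma_i\in V$ be the extension from Step 2 of the tuple with $q$ in position $i$ and zeros elsewhere. By \eqref{eq:quiet}, adding $\sigma_i$ preserves both $V_{D,y}$ and $\varepsilon$. It also flips exactly the $i$th bit of $p(0)$. So on each orbit of the span of $\sigma_1,\dots,\sigma_\ell$, the sign $\varepsilon$ is constant and $p(0)$ is uniform. The mean weight on the orbit is therefore $\pm z(P)$, and
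\[
|Z(D,y)|\le|V_{D,y}|\,|z(P)|\le|Z|.\qedhere
\]
\end{proof}

\subsection{From networks to permanents}
A \emph{gadget} is a weighted bipartite multigraph in which some vertices are \emph{ports} and the others are \emph{private}. Its \emph{signature} at a set $U$ of ports is the total weight of the matchings that cover exactly $U$ and the private vertices. A \emph{$k$-block of weight $\lambda$} is a gadget with $k$ row ports, $k$ column ports and equally many private rows and columns, whose signature is $1$ at the empty set, $\lambda$ at the set of all ports, and $0$ elsewhere.

\begin{lem}\label{lem:block}
For every $k\ge2$ and $\lambda\in\{1,-1\}$, there is a $k$-block of weight $\lambda$ with edge weights in $\frac12\mathbb Z$.
\end{lem}
\begin{proof}
For $k=2$, take the biadjacency matrix
\[
\begin{pmatrix}\lambda/2&\lambda/2&-\lambda/2\\-1&-1&1\\1&1&1\end{pmatrix},
\]
with the third row and column private. The private entry is $1$, the four $2\times2$ subpermanents containing it vanish, and the full permanent is $\lambda$.

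For $k\ge3$, let the ports be rows $R_1,\dots,R_k$ and columns $C_1,\dots,C_k$. Add a private row $R$ and a private column $C$, joined by an edge of weight $1$. Put a $2$-block of weight $\lambda$ on $R_1,R,C_1,C_2$, and a $(k-1)$-block of weight $1$ on $R_2,\dots,R_k,C,C_3,\dots,C_k$. To cover $R$ and $C$ one must use either the edge and neither block, or both blocks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:instances}]
Take the network of Lemma~\ref{lem:network}. By an \emph{element} we mean a pair consisting of a new row and a new column. Orient each wire $e$ and give it two elements $e^0,e^1$. When $e$ has value $b$, we say that its tail \emph{takes} $e^b$ and its head takes $e^{1-b}$.

For each node $v$, build a gadget $G_v$ whose ports are the vertices of both elements of every wire at $v$. Give it one private element. For each assignment $\sigma$ to the wires at $v$ with $F_v(\sigma)\ne0$, add a block of weight $F_v(\sigma)$ on the private element and the elements that $v$ takes under $\sigma$. Exactly one block must cover the private element. So the signature of $G_v$ is $F_v(\sigma)$ at the set taken under $\sigma$, and zero at all other sets. Only finitely many different gadgets $G_v$ can occur.

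Let $B$ be the biadjacency matrix of the union of the $G_v$, where the weights of parallel edges are added. It is square, its entries are bounded, and $\per(B)=Z=\kappa\,z(P)$.

Now delete $j$ rows and $j$ columns, and let $D$ be the set of nodes whose gadget loses a vertex. A vertex lies in at most two gadgets, so $|D|\le4j$. Group the perfect matchings of the remaining multigraph by the set $M$ of their edges that belong to gadgets of $D$. For an absolute constant $C_0\ge1$, the total absolute weight of all possible sets $M$ is at most $C_0^{|D|}$.

Fix $M$. The other gadgets are intact. So the sum over the remaining edges vanishes unless $M$ covers all surviving vertices that lie only in gadgets of $D$ and, on each wire leaving $D$, covers one element and avoids the other. In that case the sum equals $Z(D,y)$, where $y$ is read off from $M$ on the wires leaving $D$ and is arbitrary on the wires inside $D$. By Lemma~\ref{lem:network}, the permanent of the minor has modulus at most
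\[
C_0^{|D|}\,2^{|D|}\,|Z|\le(2C_0)^{4j}\,|\per(B)|.\qedhere
\]
\end{proof}

\section{Hardness of mean-square approximation}\label{sec:hardness}

\subsection{The reduction}

\begin{thm}\label{thm:main}
Let $f$ be a holomorphic estimator such that, for all large $n$,
\begin{equation}\label{eq:hyp}
\E_\omega\|f_{n,\omega}\|^2\le K_n^2\,n!,\qquad
\re\,\E_\omega\langle f_{n,\omega},\per\rangle\ge n!/K_n.
\end{equation}
\begin{enumerate}
\item[(i)] If $K_n\le\poly(n)$, then $\PsP\subseteq\BPP^f$.
\item[(ii)] If $K_n\le\exp(O(n^{1/100}))$, then $\PsP\subseteq\BPP^{\NP^f}$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:short} is the case $K_n=2/\eta_n$. Indeed, \eqref{eq:adv} gives $\E_\omega\|f_{n,\omega}\|^2\le4\,n!$ by the triangle inequality, and $2\re\E_\omega\langle f_{n,\omega},\per\rangle\ge\eta_n\,n!$ by expanding the square.

\begin{proof}
Let $P$ be cubic with $z(P)\ne0$, and take $B$ and $\kappa$ from Theorem~\ref{thm:instances}. A direct sum of $\Lambda$-conditioned matrices is $\Lambda$-conditioned, because each of its subpermanents is zero or a product of subpermanents of the summands. By adding an identity block, we may assume that the size $m$ of $B$ exceeds any given constant. Note that $\per(B)=Z$ is a nonzero integer.

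\medskip\noindent
\textbf{Part (i).}
Set $n=m^{32}$ and $Y=\Res f_{n,\omega}^g(B)$, with $\omega$ and $g$ random. By Theorem~\ref{thm:transfer} and \eqref{eq:hyp},
\[
\frac{\E\re Y}{\per(B)}\ge\frac1{K_n},\qquad\E|Y|^2\le4K_n^2\,|\per(B)|^2.
\]
By Chebyshev's inequality, the average of $N$ independent copies of $\re Y$ is within $|\per(B)|/(2K_n)$ of its mean, except with probability $16K_n^4/N$. So polynomially many samples give the sign of $z(P)$, with any desired inverse polynomial failure probability. Now apply Lemma~\ref{lem:cubic}.

\medskip\noindent
\textbf{Part (ii).}
Let $B'$ be the direct sum of $m$ copies of $B$. Set $n=(m^2)^{32}$ and $Y=\Res f_{n,\omega}^g(B')$. By Theorem~\ref{thm:transfer} and the inequality $\E|Y|^2\ge|\E Y|^2$,
\[
K_n^{-2}\,|\per(B)|^{2m}\le\E|Y|^2\le4K_n^2\,|\per(B)|^{2m}.
\]
The middle term is an average of nonnegative numbers, so Stockmeyer's theorem approximates it within a constant factor using an $\NP^f$ oracle. Since $\log K_n=O(m^{0.64})=o(m)$, taking the $(2m)$th root gives $|\per(B)|$, and hence $|z(P)|$, within a factor $1+o(1)$. Again apply Lemma~\ref{lem:cubic}.

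\medskip\noindent
\textbf{Finite precision.}
It remains to compute $Y$ from the oracle. Each seed has probability at least $2^{-\poly(n)}$, so $\|f_{n,\omega}\|\le2^{\poly(n)}$ for every $\omega$. By \eqref{eq:pointwise}, the function $\Phi(s,t)=f^g_{n,\omega}(sB\oplus tJ)$ is bounded by $2^{\poly(n)}$ for $|s|,|t|\le2$. Average $s^{-m}t^{m-n}\Phi(s,t)$ over all pairs of $L$th roots of unity, where $L>n$. By Cauchy's estimate, the result differs from the required coefficient by at most $2^{\poly(n)-L}$. The same applies to $B'$.

The bound \eqref{eq:pointwise} and Cauchy's estimate also show that $f_{n,\omega}$ is $2^{\poly(n)}$-Lipschitz near the query points, so we may round these points to polynomially many bits. Finally, $g$ can be sampled from random bits with arbitrarily small exponential error in total variation, and $|Y|\le2^{\poly(n)}$. Thus for any polynomial $b$ we can, in polynomial time, make the effect of all these errors on the first two moments of $Y$ smaller than $2^{-b(n)}$. This suffices because $|\per(B)|\ge1$.
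\end{proof}

\subsection{Arithmetic circuits and other applications}

\begin{cor}[Arithmetic circuits]\label{cor:circuits}
Suppose that $f$ is computed by arithmetic circuits of polynomial size and formal degree, with constants in $\mathbb Q[i]$ of polynomial bit length. (Constants count as inputs of formal degree one.) If \eqref{eq:adv} holds with $\eta_n\ge1/\poly(n)$, then $\PsP\subseteq\mathsf{P/poly}$. If it holds with $\eta_n\ge\exp(-n^{1/100})$, then the polynomial hierarchy collapses.
\end{cor}
\begin{proof}
Such circuits can be evaluated exactly by Boolean circuits of polynomial size. Theorem~\ref{thm:short} gives $\PsP\subseteq\mathsf{P/poly}$ in the first case and $\PsP\subseteq\mathsf P^{\NP}/\mathsf{poly}$ in the second. The latter collapses the hierarchy, by Toda's theorem \cite{Toda} and the Karp--Lipton theorem \cite{KarpLipton} relative to an $\NP$ oracle.
\end{proof}

The same proof applies to any holomorphic estimator whose oracle has Boolean circuits of polynomial size. The next corollary covers both the multiplicative and the additive guarantee in the usual formulation of Gaussian permanent estimation.

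\begin{cor}[High-probability guarantee]\label{cor:gpe}
Let $f$ be a holomorphic estimator with $\E|f(W)|^2\le K^2n!$, where $1\le K\le\poly(n)$. Suppose that
\[
|f(W)-\per(W)|\le\tfrac18\bigl(|\per(W)|+\sqrt{n!}\bigr)
\]
except with probability $\delta\le(8K)^{-4}/(n+1)$. Then $\PsP\subseteq\BPP^f$.
\end{cor}
\begin{proof}
We bound $\E|f(W)-\per(W)|\,|\per(W)|$. The good event contributes at most $n!/4$. Since $\E|\per(W)|^4=(n+1)(n!)^2$ \cite{AA}, H\"older's inequality shows that the bad event contributes at most $2K((n+1)\delta)^{1/4}n!\le n!/4$. Hence $\re\E_\omega\langle f_{n,\omega},\per\rangle\ge n!/2$, and Theorem~\ref{thm:main}(i) applies.
\end{proof}

\begin{cor}[Small mean]\label{cor:bias}
Let $\mu=\mu_n\in\mathbb Q[i]$ be computable in time $\poly(n)$, with $|\mu|\le n^{-1/2}$, and put $X=W+\mu J$. If a holomorphic estimator satisfies
\[
\E|f(X)-\per(X)|^2\le\frac{\E|\per(X)|^2}{4(n+1)},
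\]
then $\PsP\subseteq\BPP^f$.
\end{cor}
\begin{proof}
Let $h(W)=\per(W+\mu J)$. Expanding in subpermanents of $W$, as in \cite{EM,KL1}, gives
\[
\langle h,\per\rangle=n!,\qquad\|h\|^2=n!\sum_{k=0}^n(n)_k|\mu|^{2k}\le(n+1)\,n!.
\]
The shifted estimator $W\mapsto f(W+\mu J)$ is within $\sqrt{n!}/2$ of $h$ in root mean square. So it satisfies \eqref{eq:hyp} with $K_n=O(\sqrt n)$.
\end{proof}

\section{Universality}\label{sec:univ}
In this section $p=(p_n)$ is a family of polynomials with complex coefficients, given by an oracle as before. We say that \emph{the hardness conclusions hold for $p$} if both parts of Theorem~\ref{thm:short} hold with $p$ in place of $f$, under the same conditions on $\eta_n$.

\subsection{General entry distributions}

\begin{cor}\label{cor:multilinear}
Let $X$ have independent real or complex entries with $\E X_{ij}=0$ and $\E|X_{ij}|^2=1$. If $p_n$ is multilinear in the entries and $\E|p_n(X)-\per(X)|^2\le(1-\eta_n)\,n!$, then the hardness conclusions hold for $p$.
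\end{cor}
\begin{proof}
Multilinear monomials are orthonormal for every such law. So the mean-square error is the same as for complex Gaussian entries.
\end{proof}

\subsection{Non-holomorphic polynomials}
We treat real and complex Gaussians together. In the real case, let $\xi=W$ be a matrix of standard real Gaussians, let $p=p(X)$, and set $\mathcal D=\frac12\sum_{ij}\partial_{X_{ij}}^2$. In the complex case, let $\xi=(W,\overline W)$, let $p=p(X,Y)$, and set $\mathcal D=\sum_{ij}\partial_{X_{ij}}\partial_{Y_{ij}}$. In both cases $e^{-\mathcal D}$ maps monomials to the corresponding Hermite polynomials, so
\begin{equation}\label{eq:hermite}
e^{\mathcal D}p=\E\,p(\,\cdot+\xi),\qquad
\E\,p(\xi)\overline{h(\xi)}=\langle e^{\mathcal D}p,e^{\mathcal D}h\rangle.
\end{equation}
For polynomials of degree $O(n)$, values at complex arguments and homogeneous parts can be obtained from the oracle by univariate interpolation.

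\begin{thm}\label{thm:nonholo}
In the real or complex case, suppose that $p_n$ has total degree at most $n+k$ and
\[
\E|p_n(\xi)-\per(W)|^2\le(1-\eta_n)\,n!.
\]
If $k=O(1)$ and $\eta_n\ge1/\poly(n)$, then $\PsP\subseteq\BPP^p$. If $k\le n^{1/200}$ and $\eta_n\ge\exp(-n^{1/100})$, then $\PsP\subseteq\BPP^{\NP^p}$.
\end{thm}
\begin{proof}
Let $V$ be a copy of $\xi$, which will serve as the seed. Let $f_V(X)$ be the degree-$n$ part of $p_n(\,\cdot+V)$, with $Y$ set to $0$ in the complex case. Since $\mathcal D\per=0$, equation \eqref{eq:hermite} gives
\[
\re\E_V\langle f_V,\per\rangle=\re\E\,p_n(\xi)\overline{\per(W)}\ge\eta_n\,n!/2.
\]

We next bound the norm. On polynomials of degree at most $2n$, each partial derivative has operator norm at most $\sqrt{2n}$, so $\mathcal D$ has norm at most $2n^3$. Write $p^{(i)}$ for the degree-$i$ part of $p_n=e^{-\mathcal D}(e^{\mathcal D}p_n)$. For $i\ge n$ it involves at most $k/2$ applications of $\mathcal D$ to $e^{\mathcal D}p_n$, which has norm at most $2\sqrt{n!}$. Hence $\|p^{(i)}\|\le n^{O(k+1)}\sqrt{n!}$. The degree-$n$ part of $p_n(\,\cdot+V)$ is $\sum_{b\le k}\partial_V^b\,p^{(n+b)}/b!$, where the directional derivative $\partial_V$ has norm at most $\sqrt{2n}\,\|V\|_1$. Setting $Y=0$ does not increase the norm. Therefore
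\[
\E_V\|f_V\|^2\le n^{O(k+1)}\,n!.
\]
The coefficients of $f_V$ are polynomials in $V$ of degree at most $k$, with coefficients of size $2^{\poly(n)}$. So we may truncate $V$ and sample it from polynomially many bits, with negligible effect on both estimates. Theorem~\ref{thm:main} now applies with $K_n=n^{O(k+1)}/\eta_n$.
\end{proof}

\subsection{Output probabilities}
The output probabilities of boson sampling are proportional to $|\per(W)|^2$, and the hardness argument of \cite{AA} concerns additive error $n!/\poly(n)$. For polynomials of the same degree as $|\per(W)|^2$, hardness holds up to root mean square error nearly $n!$.

\begin{thm}\label{thm:square}
Suppose that $p_n(X,Y)$ has total degree at most $2n$ and, for complex Gaussian $W$,
\[
\E\,\bigl|p_n(W,\overline W)-|\per(W)|^2\bigr|^2\le(1-\eta_n)\,(n!)^2.
\]
Then the hardness conclusions hold for $p$.
\end{thm}
\begin{proof}
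Let $\tilde p=\sum_\alpha X^\alpha\tilde p_\alpha(Y)$ be the part of $p_n$ of bidegree $(n,n)$. The operator $e^{\mathcal D}$ does not change terms of degree $2n$, so \eqref{eq:hermite} gives
\[
\|\tilde p-\per(X)\per(Y)\|^2\le(1-\eta_n)(n!)^2.
\]
Use the random symmetry $g$ of Section~\ref{sec:faults} as a seed, and define
\[
f_g(X):=\frac{\tilde p(X,gJ)}{n!\prod_iu_iv_i}.
\]
The coefficient of $X^\alpha$ in $f_g$ is $\gamma_{\tilde p_\alpha^g}(\varnothing)$. By \eqref{eq:mean} its mean is $\langle\tilde p_\alpha,\per\rangle/n!$. By Proposition~\ref{prop:weak} its mean square is at most $\|\tilde p_\alpha\|^2/n!$. Therefore
\[
\E_g\|f_g\|^2\le\frac{\|\tilde p\|^2}{n!}\le4\,n!,\qquad
\re\E_g\langle f_g,\per\rangle=\frac{\re\langle\tilde p,\per(X)\per(Y)\rangle}{n!}\ge\frac{\eta_n\,n!}2.
\]
After sampling $g$ from random bits as before, Theorem~\ref{thm:main} applies with $K_n=O(1/\eta_n)$.
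\end{proof}

\end{document}
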